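\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theoremA}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}

\title{Noether's formula for Calabi--Yau dg categories\\ of dimension two\\[2mm]
\large La formule de Noether pour les dg-cat\'egories de Calabi--Yau de dimension deux}
\author{Claude}
\date{Autonomous unpublished manuscript}

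\begin{document}
\maketitle

\begin{abstract}
We prove that a connected, smooth and proper $2$-Calabi--Yau dg category with a smooth projective moduli space of stable objects of positive dimension has the Hochschild homology of a K3 surface or of an abelian surface. Every hyperk\"ahler manifold obtained in this way has the complex cohomology ring and the Chern numbers of a Hilbert scheme of points on a K3 surface.

\medskip
\noindent{\bf R\'esum\'e.}
Nous montrons qu'une dg-cat\'egorie $2$-Calabi--Yau connexe, propre et lisse, qui poss\`ede un espace de modules d'objets stables projectif, lisse et de dimension non nulle, a l'homologie de Hochschild d'une surface K3 ou ab\'elienne. Toute vari\'et\'e hyperk\"ahl\'erienne ainsi obtenue a l'anneau de cohomologie complexe et les nombres de Chern d'un sch\'ema de Hilbert de points sur une surface K3.
\end{abstract}

\section*{Abridged version}

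We work over $\C$. The model structure of \cite{Tabuada} leads to derived Morita theory \cite{Toen} and to moduli spaces of objects \cite{TV}. It thereby allows one to treat smooth and proper dg categories as spaces, and to ask for their classification.

A projective surface with trivial canonical bundle is a K3 surface or an abelian surface. There are many more connected dg categories whose Serre functor is the shift $[2]$, and their moduli spaces of stable objects are a main source of hyperk\"ahler manifolds. All known examples have the Hochschild homology of one of the two surfaces \cite{Kuznetsov,MS,Perry}. A category of another kind would be the natural place to look for new hyperk\"ahler manifolds. For surfaces, the number $24$ comes from Noether's formula, which involves a structure sheaf and a tangent bundle. A dg category has neither. We show that one compact moduli space, of any positive dimension, can replace them.

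\begin{theoremA}
Let $\cC$ be a connected, smooth and proper $2$-Calabi--Yau dg category with a smooth projective moduli space $M$ of stable objects, of dimension $2n>0$. Then $\cC$ has the Hochschild homology of a K3 surface $S$ or of an abelian surface. In the first case $M$ is hyperk\"ahler and has the complex cohomology ring, the Hodge numbers and the Chern numbers of $S^{[n]}$. If moreover $n=2$, then $M$ is a deformation of $S^{[2]}$.
\end{theoremA}

The category need not come from a variety, and no deformation to a surface is assumed. We start from Markman's formula for the diagonal of $M$. The Cardy condition shows that contraction with the Poisson bivector of $M$ acts on tautological classes by the rules of Gaussian matrix integrals. In this calculus a graph of genus one contributes the Euler characteristic $\chi$ of the Hochschild homology. Comparing two K\"unneth components of the diagonal then gives $\chi/12=2$ in the first case.

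\section{Preliminaries}

Dg categories are $\C$-linear, pretriangulated and idempotent complete, and are considered up to quasi-equivalence. We fix a smooth and proper dg category $\cC$ and put
$$A=\HH^*(\cC),\qquad \chi=\sum(-1)^i\dim A^i .$$
We assume that $\cC$ is {\em connected}: $A^{<0}=0$ and $A^0=\C$. We also assume that it is {\em $2$-Calabi--Yau}, and we fix an isomorphism of bimodules $\cC^\vee\simeq\cC[2]$. Thus $\HH_i(\cC)\simeq A^{2-i}$.

A {\em complete family} is a family $E=(E_m)_{m\in M}$ of objects of $\cC$, possibly twisted by a Brauer class $\alpha$, over a connected smooth projective variety $M$ of positive dimension, such that
\begin{itemize}
\item[(a)] $\Ext^i(E_m,E_{m'})=0$ for $i\le 0$, except that $\Hom(E_m,E_m)=\C$;
\item[(b)] the Kodaira--Spencer maps $T_mM\to\Ext^1(E_m,E_m)$ are bijective.
\end{itemize}
A smooth projective component, of positive dimension, of a moduli space of Gieseker or Bridgeland stable objects carries such a family. No other property of stability will be used. By Serre duality, $M$ has a nondegenerate $2$-form, and we write $\dim M=2n$. The family $E$ is untwisted on a $\mu_N$-gerbe over $M$. This gerbe has the same cotangent bundle and the same Hodge cohomology $H^{p,q}=H^q(M,\Omega^p)$ as $M$, and we omit it from the notation.

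Let $\cE$ be the perfect complex on $M\times M$ with fibres $\mathrm{RHom}(E_m,E_{m'})$, and let $\cR$ be its restriction to the diagonal $\Delta$. Then $\cR$ is an algebra in $D^b(M)$, with a trace $\tr:\cR\to\cO[-2]$ such that $\tr(XY)$ is symmetric and nondegenerate. Elements of $A$ define central elements of $\cR$, and their actions on $\cE$ through the two arguments agree.

We compute in the symmetric monoidal category $D^b(M)$, allowing morphisms of all degrees, and we write formulas with elements. A formula that is bilinear in $X,Y\in\cR$ stands for an equality of morphisms out of $\cR\otimes\cR$. A symbol such as $\sum e_i\otimes e^i$ stands for the morphism inverse to a perfect pairing. The signs given by the Koszul rule are omitted. We need the following standard form of the Cardy condition, see \cite{CW,Shklyarov}.

\begin{lemma}\label{cardy}
There is a linear form $\int$ on $A$, supported in degree $4$, which makes $A$ a graded commutative Frobenius algebra and has the following property. If $\sum\gamma_j\otimes\gamma^j$ is inverse to the pairing $\int\gamma\gamma'$, then
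\begin{equation}\label{e:cardy}
\Tr_{\cE}(f\mapsto YfX)=\sum_j\tr(X\gamma_j)\otimes\tr(\gamma^jY)
\end{equation}
as morphisms $\cR\boxtimes\cR\to\cO_{M\times M}$.
\end{lemma}

The inclusion of the chains of length zero in the relative Hochschild complex gives $\tau:\cR\to\HH_*(\cC)\otimes\cO$. Over any base, this construction commutes with dg functors and tensor products, and for the category $\Perf(\C)$ it is the usual trace; see \cite{HSS} for this functoriality. Apply it to the functor $\Hom:\cC^{op}\otimes\cC\to\Perf(\C)$. The left side of \eqref{e:cardy} becomes the value on $(\tau X,\tau Y)$ of a pairing on $\HH_*(\cC)$, which is perfect by \cite{Shklyarov}.

We have $\HH_*(\cC)^\vee=\Ext^*_{\cC^e}(\cC,\cC^\vee)=A[2]$, and $\gamma\in A$ takes the value $\tr(\gamma X)$ on $\tau X$. So the pairing is a nondegenerate tensor of degree $4$ in $A\otimes A$. The two actions of $A$ on the functor $\Hom$ agree, so multiplications by $\gamma\otimes1$ and by $1\otimes\gamma$ agree on this tensor. Its inverse is therefore of the form $\int\gamma\gamma'$.\qed

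\medskip
In particular $A$ lies in degrees $0,\dots,4$, and $\int\sum\gamma_j\gamma^j=\chi$.

Put $\g=T_M[-1]$, so that $\mathrm{Sym}^k\g^\vee=\Omega^k[k]$. We regard elements of $H^{k,*}$ as polynomials of degree $k$ on $\g$. The Atiyah class of $E$ along $M$ is a morphism $a:\g\to\cR$, which induces the Kodaira--Spencer map on the first cohomology sheaf. The {\em tautological classes} are
$$p_k(\gamma)=\tr(\gamma a^k)\in H^{k,\,k+|\gamma|-2},\qquad k\ge 0,\ \gamma\in A .$$
The class $\sigma=p_2(1)/2$ is the symplectic form. The Atiyah class of $\cE$ is $f\mapsto af-fa$, so \eqref{e:cardy} gives
\begin{equation}\label{e:ch}
\ch(\cE)=\sum_j\tr(e^{-a}\gamma_j)\otimes\tr(\gamma^je^{a}).
\end{equation}
Finally, put $B=\sum p_0(\gamma_j)\gamma^j$, so that $\tr\gamma=\int B\gamma$. We write
$$B=x+b+v,\qquad x\in H^{0,2},\quad b\in H^{0,1}\otimes A^1,\quad v\in A^2 .$$
The element $v$ is the Mukai vector of the family. Taking ranks in \eqref{e:ch}, we find that $r:=\int v^2$ equals $2-2n$.

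\section{Main theorem}

\begin{theorem}\label{main}
Let $\cC$ be a connected, smooth and proper $2$-Calabi--Yau dg category, with a complete family over a variety $M$ of dimension $2n$.
\begin{itemize}
\item[(i)] The dimensions of $\HH_i(\cC)$, for $-2\le i\le 2$, are either $1,0,22,0,1$ or $1,4,6,4,1$. In the second case $H^1(M,\C)\neq0$.
\item[(ii)] In the first case $M$ is an irreducible holomorphic symplectic manifold. If $S$ is a projective K3 surface, there is an isomorphism of bigraded algebras $H^{*,*}(M)\simeq H^{*,*}(S^{[n]})$ which preserves the Chern classes and the integral.
\item[(iii)] In the first case, if $n=2$, then $M$ is deformation equivalent to $S^{[2]}$.
\end{itemize}
\end{theorem}

\begin{remark}
The case $n=1$ is classical, and goes back to Mukai; see \cite{Bridgeland}. For derived categories of surfaces, and for categories known to deform to them, the moduli spaces are described in \cite{Yoshioka,BLMNPS}. The general theory of geometric $2$-Calabi--Yau categories is developed in \cite{Perry}. In \cite{MS}, the dimensions $1,0,22,0,1$ are part of the definition of a noncommutative K3 surface.

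The formula for the diagonal, and its use to generate the cohomology, are due to Markman \cite{Markman}. The calculus on $T_M[-1]$ comes from Rozansky--Witten theory \cite{Kapranov,RW}, which was applied to Hilbert schemes in \cite{NW}. Our contraction rules imitate the weight system of $\mathfrak{gl}_N$ \cite{BarNatan}. Part (iii) is deduced from (ii) by the recognition theorem of \cite{DHMV}.

We do not prove that every $\cC$ has a complete family, and we do not determine the deformation type of $M$ for $n\ge3$.
\end{remark}

\begin{lemma}\label{diagonal}
We have $c_{2n-1}(-\cE)=0$ and $c_{2n}(-\cE)=[\Delta]$. The theorem holds if $n=1$.
\end{lemma}

By (a) and Serre duality, the fibres of $\cE$ have cohomology in degrees $0,1,2$, and only in degree $1$ outside $\Delta$. Near a point of $\Delta$, a minimal model of $\cE$ has the form $\cO\to\cO^{2n}\to\cO$. Both differentials vanish on $\Delta$. Their derivatives in a normal direction are the products $\Ext^0\to\Ext^1$ and $\Ext^1\to\Ext^2$ with the corresponding Kodaira--Spencer class. By (b) and Serre duality, the entries of each differential generate the ideal of $\Delta$.

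We now use \cite[Lemma 4]{Markman}, which says the following. Let $V$ be a complex of vector bundles in degrees $0,1,2$, of rank $2-2n$, on a smooth projective variety. Suppose that the cokernels of the second differential and of the transpose of the first are line bundles on a smooth subvariety $Z$ of codimension $2n$. Then $c_{2n-1}(-V)=0$ and $c_{2n}(-V)=[Z]$.

We apply this after pulling back to a product of Brauer--Severi varieties, where $\cE$ becomes untwisted. The pull-back is injective on cohomology, and the untwisting multiplies $\ch(\cE)$ by the exponential of a class of type $(1,1)$. For a class of rank $2n-2$, such a multiplication fixes $c_{2n-1}$ and changes $c_{2n}$ by a multiple of $c_{2n-1}$. The first assertion follows.

If $n=1$, the minimal model is a Koszul complex, so $\cE\simeq\cO_\Delta[-2]$. Hence $E$ defines a fully faithful functor from the twisted derived category of $M$ to $\cC$, as in \cite{Bridgeland}. Its image is admissible, and the two orthogonals of the image coincide by Serre duality. They vanish because $A^0=\C$. Now $M$ is a K3 surface or an abelian surface, and the twist does not change Hochschild homology \cite{TVdB}.\qed

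\medskip
From now on $n\ge2$, so that $r\ne0$. We have
\begin{equation}\label{e:traces}
\tr 1=0,\qquad \tr v=r,\qquad \tr v^2=rx .
\end{equation}
The central element $\eta=(v-x/2)/r$ of $\cR$ therefore satisfies $\tr\eta=1$ and $\tr\eta^2=0$. We replace $a$ by $a-\tr(\eta a)$, including in the definition of the $p_k(\gamma)$. Since $\tr a=0$ for degree reasons, we now have $\tr(\eta a)=0$ and $p_1(1)=p_1(v)=0$.

Let $\kappa$ be the new value of the right side of \eqref{e:ch}, and let $c=\sum c_i$ be the total Chern class associated with $-\kappa$. The class $\kappa$ is $\ch(\cE)$ times the exponential of a class of type $(1,1)$. As above, we still have
$$c_{2n-1}=0,\qquad c_{2n}=[\Delta].$$
The part of $c$ which lies in $H^{0,*}\otimes H^{*,*}$ is
\begin{equation}\label{e:c}
\exp\Big(\sum_{k\ge1}\frac{(-1)^k}{k}\sum_jp_0(\gamma_j)\otimes p_k(\gamma^j)\Big).
\end{equation}

\begin{lemma}\label{generation}
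The tautological classes generate the algebra $H^{*,*}$, and $x\neq0$.
\end{lemma}

The class $[\Delta]=c_{2n}$ lies in the tensor square of the subalgebra that they generate, and it acts as the identity on $H^{*,*}$. This proves the first assertion. If $x=0$, the part of \eqref{e:c} in $H^{0,*}\otimes H^{*,0}$ is $e^t$ for some $t\in H^{0,1}\otimes H^{1,0}$. From $c_{2n-1}=0$ we get $t^{2n-1}=0$. So $[\Delta]$ has no component in $H^{0,2n}\otimes H^{2n,0}$, which is impossible since $\sigma^n\ne0$.\qed

\medskip
Let us now compute with these classes. Let $\Pi=\sum f_i\otimes f^i$ be inverse to the symmetric pairing on $\g$ induced by $a$ and $\tr$. It is the Poisson bivector of $M$. If $f\in H^{2k,*}$ is the polynomial associated with a multilinear form on $\g^{\otimes 2k}$, let $\langle f\rangle\in H^{0,*}$ be the sum of the contractions of this form with $\Pi^{\otimes k}$, over the $(2k-1)!!$ ways of pairing its arguments. This sum depends only on $f$. For $k\le n$ we have
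\begin{equation}\label{e:wick}
\frac{\sigma^{n-k}}{(n-k)!}\,f=(-1)^k\langle f\rangle\,\frac{\sigma^n}{n!}.
\end{equation}
Indeed, both sides are induced by bundle maps $\Omega^{2k}\to\Omega^{2n}$ which are invariant under the symplectic group in each fibre. It is thus enough to compare them on $\sigma^k$. The categorical dimension of $\g$ is $d=-2n$, and the usual count of pairings gives
$$\langle\sigma^k\rangle=\tfrac d2\big(\tfrac d2+1\big)\cdots\big(\tfrac d2+k-1\big)=(-1)^k\frac{n!}{(n-k)!}.$$
This proves \eqref{e:wick}. Let $I$ denote the ideal of $H^{*,*}$ generated by $H^{0,1}$.

\begin{lemma}\label{contractions}
If $f$ is a monomial in the tautological classes, then $\langle f\rangle$ is given by a polynomial in the classes $p_0(\gamma)$ which depends only on the monomial and on the triple $(A,\int,v)$. Modulo $I$, we have
\begin{align*}
\langle p_2(v)\rangle&=(2r-1)\,x,\\
\langle p_4(1)\rangle&=(6r+\chi-18)\,x,\\
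\langle p_3(1)^2\rangle&=3(3r+\chi-18)\,x .
\end{align*}
\end{lemma}

By (a) and (b), the morphism $(1,a,\eta):\cO\oplus\g\oplus\cO[-2]\to\cR$ is an isomorphism on cohomology sheaves. The elements $1,\eta$ form a hyperbolic pair orthogonal to $\g$. So the inverse of the trace pairing of $\cR$ is
$$\sum e_i\otimes e^i=\Pi+1\otimes\eta+\eta\otimes1 .$$
By definition $\sum\tr(Xe_i)\,e^i=X$. Restricting \eqref{e:cardy} to the diagonal gives $\sum e_iXe^i=\sum\tr(X\gamma_j)\gamma^j$. We obtain two rules:
\begin{align}
\sum_i\tr(Xf_i)\tr(f^iY)&=\tr(XY)-\tr(X)\tr(\eta Y)-\tr(\eta X)\tr(Y),\label{e:join}\\
\sum_if_iXf^i&=\sum_j\tr(X\gamma_j)\gamma^j-2\eta X .\label{e:cut}
\end{align}
The first removes a copy of $\Pi$ which joins two traces. The second removes one which lies inside a single trace. After all copies have been removed, only traces of elements of $A$ remain. This proves the first assertion.

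We now work modulo $I$, so that $B=x+v$. By \eqref{e:cut},
$$u:=\sum f_if^i=B-2\eta=\Big(1+\frac1r\Big)x+\Big(1-\frac2r\Big)v .$$
From \eqref{e:traces} we get
\begin{gather*}
\tr u=r-2,\qquad \tr(vu)=(2r-1)x,\qquad \tr u^2=3(r-2)x,\\
\tr(\eta u)=\tr(\eta B)=\tfrac32x .
\end{gather*}
Since $\langle p_2(v)\rangle=\tr(vu)$, the first formula follows.

Two of the three pairings in $p_4(1)$ give $\tr u^2$. The third is the graph of genus one. By \eqref{e:cut} and then \eqref{e:join}, it gives
\begin{align*}
\sum_{i,l}\tr(f_if_lf^if^l)&=\sum_{i,j}\tr(f_i\gamma_j)\tr(\gamma^jf^i)-2\tr(\eta u)\\
&=\sum_j\tr(\gamma_j\gamma^j)-2\tr(\eta B)-2\tr(\eta u)=(\chi-6)x .
\end{align*}
The sum is $(6r+\chi-18)x$.

Of the fifteen pairings in $p_3(1)^2$, nine join the two traces by a single copy of $\Pi$. Each of them gives
$$\sum_i\tr(uf_i)\tr(f^iu)=\tr u^2-2\tr(u)\tr(\eta u)=0 .$$
The other six join them by three copies. Remove one copy by \eqref{e:join}, and use $\sum_l\tr(f_if_l)f^l=f_i$. Three of these pairings give $\tr u^2-2\tr(\eta u)=(3r-9)x$. The other three give $(\chi-6)x-2\tr(\eta u)=(\chi-9)x$. The sum is $3(3r+\chi-18)x$.\qed

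\begin{lemma}\label{noether}
Modulo $I$ in each factor, the components of $[\Delta]$ in $H^{0,2n}\otimes H^{2n,0}$ and in $H^{0,2n-2}\otimes H^{2n,2}$ are respectively
$$x^n\otimes\frac{\sigma^n}{n!}\qquad\mbox{and}\qquad\Big(\frac{\chi}{12}-1\Big)\,x^{n-1}\otimes\frac{x\sigma^n}{n!}.$$
\end{lemma}

Modulo $I$, the expression \eqref{e:c} is
$$\exp\Big(\sum_{k\ge2}\frac{(-1)^k}{k}\big(x\otimes p_k(1)+1\otimes p_k(v)\big)\Big),$$
where $p_k(1)\in H^{k,k-2}$ and $p_k(v)\in H^{k,k}$. Its part in $H^{0,*}\otimes H^{*,0}$ is $e^{x\otimes\sigma}$, which gives the first component. Its part in $H^{0,*}\otimes H^{*,2}$ is
$$e^{x\otimes\sigma}\Big(\frac{1\otimes p_2(v)}2+\frac{x\otimes p_4(1)}4+\frac{x^2\otimes p_3(1)^2}{18}\Big).$$
By \eqref{e:wick}, the second component is $x^{n-1}\otimes w\sigma^n/n!$, with
$$w=-\frac{\langle p_2(v)\rangle}2+\frac{\langle p_4(1)\rangle}4-\frac{\langle p_3(1)^2\rangle}{18}.$$
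This also holds for $n=2$, where $p_3(1)^2\in H^{6,2}$ is zero. By Lemma \ref{contractions}, the terms in $r$ cancel and $w=(\chi/12-1)x$.\qed

\begin{lemma}\label{K3}
If $A^1=0$, then $\dim A^2=22$.
\end{lemma}

We have $A^3=0$ by duality. By Lemma \ref{generation}, the algebra $H^{0,*}$ is generated by $x$. So $I=0$, and $x^n\neq0$ because $H^{0,2n}\neq0$. Compare the components in $H^{0,2n}\otimes H^{2n,2}$ of the two sides of
$$(x\otimes1)[\Delta]=(1\otimes x)[\Delta].$$
Lemma \ref{noether} gives $\chi/12-1=1$, that is, $\chi=24$.\qed

\begin{lemma}\label{abelian}
If $A^1\neq0$, then $\dim A^1=\dim H^{1,0}=4$ and $\dim A^2=6$.
\end{lemma}

Put $h=\dim A^1=\dim A^3$. Let us show first that $p_1:A^1\to H^{1,0}$ and $p_0:A^3\to H^{0,1}$ are bijective. They are surjective by Lemma \ref{generation}. An element $\xi\in A^1$ has an image in $H^1(M,\cR)=H^{0,1}\oplus H^0(M,T_M)$, whose second component corresponds to $p_1(\xi)$ under the symplectic form. If $p_1(\xi)=0$, then $\xi$ acts on $E$ as a class $\theta\in H^{0,1}$. Hence $\theta\otimes1$ and $1\otimes\theta$ act in the same way on $\cE$. Taking traces gives $r(\theta\otimes1-1\otimes\theta)=0$, so $\theta=0$. If $\xi$ were nonzero, then $A^4=\xi A^3$ would act as zero on $E$, contradicting $x\ne0$. Thus $p_1$ is bijective. So is $p_0$, by Hodge symmetry.

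Since $K_M$ is trivial, $\mathrm{Aut}^0(M)$ is an abelian variety, and the natural map $\mathrm{Aut}^0(M)\to\mathrm{Alb}(M)$ is an isogeny \cite{Beauville}. In particular, vector fields and $1$-forms on $M$ are in perfect duality. The alternating form
$$\omega(\xi,\xi')=\tr(\xi\xi')=\int v\xi\xi'$$
on $A^1$ is therefore nondegenerate, and $h$ is even.

By \cite[\S3]{TV}, the autoequivalences of $\cC$ form a group scheme locally of finite type with Lie algebra $A^1$. Let $G$ be its identity component. By the same reference, the simple objects without negative self-extensions form an algebraic space. By (a) and (b), $M$ is open in it. As $M$ is proper, the elements $g\in G$ with $gM\subset M$ form an open submonoid, which must be all of $G$. We have just seen that $G\to\mathrm{Aut}^0(M)$ is bijective on Lie algebras. So $G$ is an abelian variety, and an orbit map $G\to M$ induces an isomorphism $H^{0,1}\simeq H^1(G,\cO)$.

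Conjugation by the universal autoequivalence, which does not depend on its twist, defines an algebra homomorphism
$$\rho:A\to A\otimes H^*(G,\cO),$$
equal to the identity modulo $H^{>0}(G,\cO)$. Its next term associates with each $\lambda\in H^1(G,\cO)^\vee$ a derivation $\partial_\lambda$ of $A$ of degree $-1$. The Calabi--Yau structure is unique up to a scalar, so the abelian variety $G$ preserves it. Consequently the pull-back of $p_0(\gamma)$ by the orbit map is $\int v\rho(\gamma)$.

Let $\lambda\neq0$. Since $p_0$ is surjective, there is $\gamma\in A^3$ with $\int v\,\partial_\lambda\gamma\neq0$. Applying $\partial_\lambda$ to $v\gamma=0$ shows that $\partial_\lambda v\ne0$. Applying it to $v^2\xi=0$, for $\xi\in A^1$, gives
$$r\,\partial_\lambda\xi=-2\,\omega(\partial_\lambda v,\xi).$$
So $\partial_\lambda$ is nonzero on $A^1$. By dimension, every linear form on $A^1$ extends to a derivation of $A$. It follows that multiplication by a nonzero $\xi\in A^1$ makes $A$ a contractible complex, whence $\chi=0$. It also follows that the product of the elements of a basis of $A^1$ is nonzero, whence $h\le4$.

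It remains to exclude $h=2$. Let $\theta_1,\theta_2$ be a basis of $H^{0,1}$. The action of $G$ on $M$ provides derivations $\partial_1,\partial_2$ of $H^{*,*}$, of bidegree $(0,-1)$, with $\partial_i\theta_j=\delta_{ij}$. A generator $t$ of $H^{0,2n}$ is killed by $\theta_1$ and $\theta_2$, so $t=\theta_1\theta_2\,\partial_2\partial_1t$. Since $H^{0,*}$ is generated by $\theta_1,\theta_2,x$, this forces $\theta_1\theta_2x^{n-1}\neq0$. Thus neither $x^{n-1}$ nor $x$ lies in $I$. As $\chi=0$, Lemma \ref{noether} shows that $[\Delta]$ is nonzero modulo $I$ in each factor.

On the other hand, $[\Delta]$ is killed by $\theta_1\otimes1-1\otimes\theta_1$. Applying $\partial_1\otimes1$ to this relation shows that $[\Delta]$ is a multiple of that class. This is a contradiction. Hence $h=4$, and $\chi=0$ gives $\dim A^2=6$.\qed

\medskip
Let us now describe $M$ when $A^1=0$.

\begin{lemma}\label{ring}
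If $A^1=0$, then assertion (ii) holds, and the isomorphism can be chosen to preserve $\kappa$.
\end{lemma}

By Lemma \ref{generation}, the algebra $H^{*,0}$ is generated by $\sigma$. A compact K\"ahler symplectic manifold with this property is simply connected \cite[Proposition A.1]{HN}. So $M$ is irreducible holomorphic symplectic.

Let $F$ be the free bigraded commutative algebra on symbols $p_k(\gamma)$, linear in $\gamma$. Here we omit the symbols of negative second degree, and we put $p_0(\gamma)=\int v\gamma$ for $\gamma\in A^2$. The map $F\to H^{*,*}$ is surjective. By Poincar\'e duality, its kernel is the radical of the form $(f,f')\mapsto\int_Mff'$.

The first component in Lemma \ref{noether} shows that $\int_Mx^n\sigma^n/n!=1$. If $f\in F$ has bidegree $(2n,2n)$, then \eqref{e:wick} shows that $(-1)^n\int_Mf$ is the coefficient of $x^n$ in $\langle f\rangle$. By Lemma \ref{contractions}, this number depends only on $f$ and on $(A,\int,v)$. So this triple determines the bigraded algebra $H^{*,*}$ and its integral. It also determines $\kappa$, and hence $\ch(T_M)=2-\kappa|_\Delta$.

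By Lemma \ref{K3}, the triple amounts to a nondegenerate complex quadratic space $A^2$ of dimension $22$, with a vector of square $2-2n\ne0$. Such a pair is unique up to isomorphism. The ideal sheaves of subschemes of length $n$ form a complete family in $\Perf(S)$ over $S^{[n]}$, so the same description applies to $S^{[n]}$.\qed

\begin{lemma}\label{fourfold}
If $A^1=0$ and $n=2$, then $M$ is deformation equivalent to $S^{[2]}$.
\end{lemma}

We identify $H^{*,*}$ with $H^*(M,\C)$, compatibly with Chern classes. Let $q$ be the form on $H^2(M,\C)$ obtained from the Beauville--Bogomolov form of $S^{[2]}$ by Lemma \ref{ring}. The known formulas for $S^{[2]}$, see \cite{EGL}, give
$$\int_M\ell^4=3q(\ell)^2,\qquad\int_Me^\ell\,\mathrm{td}(M)=\binom{q(\ell)/2+3}{2}.$$
We have $\kappa=\ch(\cE)\exp(-c_1(\cE)/r)$, because the part of $\kappa$ of degree $2$ vanishes. For $S^{[2]}$, the component of $\kappa$ in $H^2\otimes H^2$ is, up to sign, the inverse of the Beauville--Bogomolov form \cite{Markman2}. So on $M$ it is $\pm q^{-1}$, and $q$ is rational. For $\ell\in H^2(M,\Z)$, the second integral above is an integer by the index theorem. This forces $q(\ell)/2\in\Z$. Thus $(H^2(M,\Z),q)$ is an even lattice of rank $23$. It is indefinite, since the first formula makes $q$ proportional to the Beauville--Bogomolov form of $M$.

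Represent a basis of $H_2(M,\Z)$ by maps from spheres $\Sigma_i$, and trivialize $\alpha$ topologically on each of them. Then $\cE$ defines a class in the topological $K$-theory of $\Sigma_i\times\Sigma_j$. Its Chern character is integral. Write $d_i$ and $d'_j$ for the degrees of this class on the two factors, and $e_{ij}$ for the top component of its Chern character. Since $r=-2$, we get
$$\pm q^{-1}(\Sigma_i,\Sigma_j)=e_{ij}+\tfrac12d_id'_j .$$
So the matrix of $2q^{-1}$ is integral and has rank at most one modulo $2$. The discriminant group of $q$ therefore has order at most $2$.

An even indefinite lattice whose rank exceeds by at least $3$ the minimal number of generators of its discriminant group contains a unimodular hyperbolic plane \cite[Corollary 1.13.5]{Nikulin}. Its standard basis gives classes $\ell,\ell'\in H^2(M,\Z)$ with $\int_M\ell^4=0$ and $\int_M\ell^2\ell'^2=2$. By \cite[Theorem 1.5]{DHMV}, a hyperk\"ahler fourfold with two such classes is deformation equivalent to $S^{[2]}$.\qed

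\medskip
The case $n=1$ is Lemma \ref{diagonal}. For $n\ge2$, assertion (i) follows from Lemmas \ref{K3} and \ref{abelian}, assertion (ii) from Lemma \ref{ring}, and assertion (iii) from Lemma \ref{fourfold}. This proves Theorem \ref{main}.

\end{document}
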